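\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\HH{\mathbb{H}}
\def\FF{\mathcal{F}}
\def\EE{\mathcal{E}}
\def\BB{\mathcal{B}}
\def\LL{\mathcal{L}}
\def\MM{\mathcal{M}}
\def\I{\mathrm{I}}
\def\K{\mathrm{K}}
\def\T{\mathrm{T}}
\def\U{\mathrm{U}}
\def\db{\overline{\partial}}
\def\dzb{\partial_{\overline{z}}}
\def\loc{\mathrm{loc}}
\def\wt{\widetilde}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[The focussing Plancherel identity]{On Plancherel's identity and resolution into lumps for the focussing Davey--Stewartson system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the scattering transform of the $\db$-Dirac system associated with the focussing Davey--Stewartson II equation, which is undefined on a set of exceptional points. We prove that every potential in $L^2(\R^2)$ has only finitely many exceptional points, and that Plancherel's identity holds once a positive integer multiple of the soliton mass is added for each of them. We deduce that every $L^2$ solution, whether it is global or blows up, resolves into a linear wave and finitely many rational lumps. In particular, blow--up occurs at finitely many points and the concentrated mass is quantised. We also show by an example that the lumps cannot in general be replaced by solitary waves.
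\end{abstract}

\maketitle

\section{Introduction}

Identifying $\R^2$ with $\C$ and writing $e_k(z)=e^{kz-\overline{k}\overline{z}}$, the Fourier transform
$$
\widehat{q}(k)=\frac1\pi\int_{\C}e_{-k}(z)\,q(z)\,dz
$$
satisfies Plancherel's identity $\|\widehat q\|_2=\|q\|_2$. The identity has a dynamical meaning. Put $q^\lambda=e^{i\lambda(z^2+\overline z^2)}q$ for $\lambda\in\R$. For $t>0$, the nonelliptic Schr\"odinger group $\U(t)=e^{it(\partial_z^2+\dzb^2)}$ is given by
\begin{equation}\label{linear}
\U(t)q=\T_t\,\widehat{q^{1/4t}},\qquad \T_ts(z)=\frac1{2t}\,e^{i(z^2+\overline z^2)/4t}\,s\Big(\frac{iz}{2t}\Big).
\end{equation}
Thus $|\widehat q|^2$ is the distribution of the radiated mass among the velocities, and the identity says that all of the mass is radiated.

Fokas and Ablowitz \cite{FA} introduced a nonlinear transform $\FF$ that plays the same role for the Davey--Stewartson II equation. In the defocussing case, Plancherel's identity for $\FF$ was proved for Schwartz functions by Beals and Coifman \cite{BC}, for $L^1\cap L^\infty$ by Sung \cite{S}, and for small $L^2$ functions by Brown \cite{B}. Perry \cite{P1} treated the weighted Sobolev space $H^{1,1}$, and Astala, Faraco and Rogers \cite{AFR} treated $H^{s,s}$ with $0<s<1$ (see also \cite{BOP}). Finally Nachman, Regev and Tataru \cite{NRT} reached the whole of $L^2$, and deduced that all defocussing solutions scatter.

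Here we are concerned with the focussing equation
\begin{equation}\label{ds}
i\partial_tq+(\partial_z^2+\dzb^2)q+4q\Re\BB\big[|q|^2\big]=0,
\end{equation}
where $\BB=\partial_z\dzb^{-1}$ is the Beurling transform. The scattering problem now fails to be uniquely solvable for $k$ in an exceptional set $\EE(q)$, and Plancherel's identity is false. Indeed the soliton $Q=(1+|z|^2)^{-1}$ of Arkadiev, Pogrebkov and Polivanov \cite{APP} has mass $\|Q\|_2^2=\pi$, while $\FF[Q]=0$. Ozawa \cite{O} used $Q$ to construct a solution that blows up. Many further rational solutions are known \cite{MS,VA,T,H}, whose masses, and losses of mass at singular times, are multiples of $\pi$. The effect of small perturbations of $Q$ on the exceptional set was studied in \cite{GK,PS,P2}. Much less is known about general large data. For analytic data with exponential decay, Lakshtanov and Vainberg \cite{LV} constructed solutions away from a real analytic variety; they had to allow for curves of exceptional points and curves of singularities. On numerical evidence, Klein and Stoilov \cite{KS} conjectured that for smooth data with a single maximum the blow--up profile is $Q$.

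We settle the Plancherel problem in the focussing case, with no assumption of smallness, regularity or decay. In Theorem~\ref{planch} we prove that for every $q\in L^2$ the set $\EE(q)$ is finite, and that
$$
\|q\|_2^2=\|\FF[q]\|_2^2+\pi\sum_{k\in\EE(q)}N_q(k),
$$
where the $N_q(k)$ are positive integers.

We then use this to describe the final behaviour of every $L^2$ solution of \eqref{ds}. Its lifespan $T\in(0,\infty]$ is the first time $t$ at which $q_0^{1/4t}$ has an exceptional point. In Theorem~\ref{resolution} we find $q_+\in L^2$ such that any sequence $t_n\uparrow T$ has a subsequence along which
$$
q(t_n)=\U(t_n)q_++\sum_{l=1}^J\frac{e_{k_l}(\cdot-z_{l,n})}{\rho_{l,n}}\,b_l\Big(\frac{\cdot-z_{l,n}}{\rho_{l,n}}\Big)+o(1)\quad\text{in }L^2.
$$
The $b_l$ belong to an explicit family of rational functions, which we call lumps, with masses in $\pi\mathbb{N}$. The widths $\rho_{l,n}$ are small compared with the parabolic scale, which is $\sqrt{T-t_n}$ if $T<\infty$ and $\sqrt{t_n}$ if $T=\infty$. At that scale the lumps sit at the zeros of explicit polynomials, and at a simple zero the lump is the soliton $Q$. In particular, if $T<\infty$ then the solution converges in $L^2$ away from finitely many points, each of which absorbs an integer multiple of $\pi$. This is the analogue of the mass quantisation conjectured by Merle and Rapha\"el \cite{MR} for the mass--critical Schr\"odinger equation. For a resolution theorem for another mass--critical integrable equation, see Kim and Kwon \cite{KK}.

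The soliton resolution conjecture would predict that the $b_l$ can always be taken to be solitary waves. This is false for \eqref{ds}, even along a sequence of times, as we show in Theorem~\ref{example}. The reason is that a narrow lump continues to act on a wider one through the nonlocal term, however different their widths.

The main idea is that, near an exceptional point, the scattering problem reduces to a quaternionic matrix $A$ whose dependence on $k$ is given by a Weierstrass representation, in the sense of the theory of surfaces in $\R^4$. The scattering transform is then the corresponding Moutard transform of a square integrable function. These algebraic constructions are well known in the physical variable; see \cite{MS,FLPP,T}. For $q\in L^2$ the matrix $A$ is not smooth, but we will see that its rescalings converge to polynomials, and the integers arise as their degrees.

The next section contains the definition of the transform, the reduction, and the identity for test functions. In the third section we extend these objects to $L^2$, using an estimate from \cite{NRT}, and in the fourth we prove the key lemma on rescalings. The three theorems described above are proved in the last three sections.

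\section{The Plancherel identity for test functions}

The focussing scattering solutions are the solutions of
\begin{equation}\label{scat}
\dzb u_1=-e_{-k}q\,\overline{u_2},\qquad \dzb u_2=e_{-k}q\,\overline{u_1},
\end{equation}
that tend to $(1,0)$ at infinity. We write quaternions as $h=[h]_1+[h]_2\,j\in\HH$ with $[h]_1,[h]_2\in\C$, where $j^2=-1$ and $jc=\overline cj$ for $c\in\C$. With $u=u_1+u_2j$ and $p=e_{-k}q$, the system becomes $\dzb u=pju$. Here $i$ acts on the left, so the equation is linear over $\HH$ acting on the right.

For $p\in L^2$ we define
$$
\K_pv=\dzb^{-1}[pjv].
$$
By the Hardy--Littlewood--Sobolev inequality, $\K_p$ has norm at most $C_r\|p\|_2$ on $L^r(\C;\HH)$ for $2<r<\infty$. Unless we say otherwise it acts on $L^4$. It is compact; this follows from Rellich's theorem and the decay of the Cauchy kernel if $p$ is a test function (that is, $p\in C_c^\infty$), and by approximation in general. The exceptional set of $q\in L^2$ is
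$$
\EE(q)=\{k\in\C:\ \I-\K_{e_{-k}q}\ \text{is not invertible}\}.
$$
If $q$ is a test function and $k\notin\EE(q)$, then \eqref{scat} has a unique solution with $u-1\in L^4$. Near infinity it has a Laurent series $u=1+z^{-1}(a+sj)+\cdots$, where
\begin{equation}\label{def}
a(k)=-\frac1\pi\int e_{-k}q\,\overline{u_2}\,dz,\qquad \FF[q](k):=s(k)=\frac1\pi\int e_{-k}q\,\overline{u_1}\,dz.
\end{equation}

\begin{lem}\label{osc}
If $g$ is a test function, then
\begin{equation}\label{decay}
\big\|\dzb^{-1}[e_{-k}g^\lambda]\big\|_4\le C_g(1+|k|+|\lambda|)^{-3/4}.
\end{equation}
If $q\in L^2$, then $\|\K^2_{e_{-k}q^\lambda}\|\to0$ as $|k|+|\lambda|\to\infty$, and so $\EE(q)$ is compact. If $\I-\K_{e_{-k}q^\lambda}$ is invertible for all $(k,\lambda)$ in a closed set, then $(\I-\K_{e_{-k}\varphi^\lambda})^{-1}$ is uniformly bounded for $(k,\lambda)$ in that set and $\varphi$ in an $L^2$--neighbourhood of $q$.
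\end{lem}

\begin{proof}
Write $e_{-k}g^\lambda=e^\theta g$, so that $\theta$ is imaginary and $\theta':=\dzb\theta=\overline k+2i\lambda\overline z$. If $h$ vanishes near the zero of $\theta'$, then
\begin{equation}\label{parts}
\dzb^{-1}[e^\theta h]=e^\theta h/\theta'-\dzb^{-1}\big[e^\theta\dzb(h/\theta')\big].
\end{equation}
Let $g$ be supported in $|z|\le R$, and let $|k|+|\lambda|$ be large. If $|k|\ge4R|\lambda|$, then \eqref{parts} gives the bound $C|k|^{-1}$. Otherwise we cut $g$ smoothly at distance $\delta=|\lambda|^{-1/2}$ from the zero of $\theta'$. The inner part has $L^{4/3}$ norm at most $C\delta^{3/2}$, and by \eqref{parts} the outer part contributes at most $C|\lambda|^{-1}\delta^{-1/2}$. This proves \eqref{decay}.

By density it follows that $\K_{e^\theta q}\to0$ strongly. As $\K_{e^\theta q}^2=\K_{e^\theta q}\K_qe^{-\theta}$ and $\K_q$ is compact, the square tends to zero in norm. The remaining assertions follow from $(\I-\K)^{-1}=(\I+\K)(\I-\K^2)^{-1}$, the norm continuity in $(k,\lambda)$, and the bound $\|\K_{e^\theta\varphi}-\K_{e^\theta q}\|\le C\|\varphi-q\|_2$.
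\end{proof}

We now describe the reduction to a matrix. Fix $q\in L^2$ and $k_0\in\C$, and let $d\ge0$ be the quaternionic dimension of the kernel of $\I-\K_{e_{-k_0}q}$. Let $f$ be a row and $g$ a column, each consisting of $d$ quaternionic test functions. For $\varphi\in L^2$, $k\in\C$ and $\lambda\in\R$ we put
$$
E=e^{kz-i\lambda z^2},\qquad p=e_{-k}\varphi^\lambda,\qquad F=E^{-1}f,\qquad \ell v=\int gEv\,dz,
$$
and $\wt\K=\K_p+\dzb^{-1}[F]\,\ell$. We choose $f$ and $g$ so that, at $(\varphi,k,\lambda)=(q,k_0,0)$, the entries of $\dzb^{-1}F$ span a complement of the range of $\I-\K_p$ and $\ell$ is injective on its kernel. Then $\I-\wt\K$ is injective at that point. By the Fredholm alternative and continuity, it has a uniformly bounded inverse for $k$ in a closed disc $D$ centred at $k_0$ and $(\varphi,\lambda)$ in a neighbourhood $O$ of $(q,0)$.

Define the row $H=(\I-\wt\K)^{-1}\dzb^{-1}F$ and the $d\times d$ matrix $A=\I+\ell H$. With $\LL=\dzb-pj$ we have $\LL H=FA$, and any $v\in L^4$ with $\LL v=0$ satisfies $v=-H\ell v$. Hence $c\mapsto Hc$ is an isomorphism from the kernel of $A$ to that of $\I-\K_p$. We write $\det A\ge0$ for the determinant of $A$ regarded as a complex $2d\times2d$ matrix. Then
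\begin{equation}\label{zeros}
\EE(\varphi^\lambda)\cap D=\{\det A=0\},\quad\text{and}\quad A(k_0)=0\ \text{ if }(\varphi,\lambda)=(q,0).
\end{equation}

Suppose now that $\varphi$ is a test function. Let $\wt u$ be the solution of $\LL\wt u=F\ell\wt u$ with $\wt u-1\in L^4$, and define the column $X=\ell\wt u$. For large $z$ we have
\begin{align*}
\wt u&=1+z^{-1}(\alpha+\sigma j)+z^{-2}(\alpha^\flat+\sigma^\flat j)+\cdots,\\
H&=z^{-1}Y+z^{-2}Y^\flat+z^{-3}Y^\sharp+\cdots,
\end{align*}
where $\alpha,\sigma,\alpha^\flat,\sigma^\flat$ are complex and $Y,Y^\flat,Y^\sharp$ are quaternionic rows. Since $\varphi$, $f$ and $g$ have compact support, all of these objects are real analytic in $(k,\lambda)$, and the series can be differentiated term by term. Where $A$ is invertible, the scattering solution of $\varphi^\lambda$ is $u=\wt u-HA^{-1}X$, so its coefficients \eqref{def} satisfy
\begin{equation}\label{moutard}
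a+sj=\alpha+\sigma j-YA^{-1}X.
\end{equation}
If $d=0$, then simply $\wt u=u$, $\alpha=a$ and $\sigma=s$.

We write $\partial_1,\partial_2$ for the derivatives with respect to $\Re k$ and $\Im k$, and $\partial,\db$ for $\frac12(\partial_1\mp i\partial_2)$. When $i$ acts on the right we write $\partial_*$ and $\db_*$, so that
$$
\partial_*h=\partial[h]_1+\db[h]_2\,j,\qquad \db_*h=\db[h]_1+\partial[h]_2\,j.
$$

\begin{lem}\label{algebra}
For test functions $\varphi$ we have $\db\alpha=-|\sigma|^2$ and
\begin{equation}\label{weier}
\db_*X=X\sigma j,\qquad \db Y=\sigma jY,\qquad \partial_1A=XY,\qquad\partial_2A=XiY.
\end{equation}
Moreover
\begin{equation}\label{time}
\begin{aligned}
(\partial_\lambda X)i&=\partial_*^2X-\db_*^2X+2X\big((\partial\sigma)j-\partial\alpha\big),\\
-i\partial_\lambda Y&=\partial^2Y-2(\partial\alpha)Y-\sigma j\partial Y+(\db\sigma)jY,\\
\partial_\lambda A&=Xi\,\partial Y-(\partial_*X)iY,
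\end{aligned}
\end{equation}
and
\begin{equation}\label{dsk}
i\partial_\lambda\sigma+(\partial^2+\db^2)\sigma=4\sigma\Re\partial\alpha.
\end{equation}
\end{lem}

\begin{proof}
The operator $\chi\mapsto\dzb\chi-\varphi j\chi-f\int g\chi$ does not depend on $(k,\lambda)$. It annihilates $\psi=E\wt u$ and sends $\Gamma=EH$ to $f$, so it annihilates the derivatives of both with respect to the parameters. We use repeatedly that if it annihilates $\chi$, and $E^{-1}\chi=c+O(1/z)$, then $\chi=\psi c$, because $\I-\wt\K$ is injective. Inspecting the Laurent series, we first obtain
\begin{equation}\label{dual}
\db_*\psi=\psi\sigma j,\qquad\partial_1\Gamma=\psi Y,\qquad\partial_2\Gamma=\psi iY.
\end{equation}
Integrating against $g$ gives the equations for $X$ and $A$ in \eqref{weier}. We can also write \eqref{dual} as
$$
\db\wt u_1=-\overline\sigma\wt u_2,\quad (z+\partial)\wt u_2=\sigma\wt u_1,\quad \db H=\wt u_2jY,\quad(z+\partial)H=\wt u_1Y.
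$$
Comparing coefficients gives the equations for $\alpha$ and $Y$, as well as
$$
\sigma^\flat=\alpha\sigma-\partial\sigma,\qquad Y^\flat=\alpha Y-\partial Y,\qquad Y^\sharp=\alpha^\flat Y-\partial Y^\flat.
$$

Next let $\chi=(\partial_\lambda\psi)i-\partial_*^2\psi+\db_*^2\psi$. Then
$$
E^{-1}\chi=\big(i\partial_\lambda-2z\partial-\partial^2+\db^2\big)\wt u_1+\big(-i\partial_\lambda+2z\partial+\partial^2-\db^2\big)\wt u_2\,j,
$$
so that $\chi=2\psi((\partial\sigma)j-\partial\alpha)$. This gives the first line of \eqref{time}. The coefficient of $z^{-1}j$ in the same identity reads
$$
-i\partial_\lambda\sigma+2\partial\sigma^\flat+\partial^2\sigma-\db^2\sigma=2\alpha\partial\sigma-2\sigma\overline{\partial\alpha},
$$
which is \eqref{dsk}. Finally,
\begin{align*}
E^{-1}\partial_\lambda\Gamma&=-izY-iY^\flat+z^{-1}(\partial_\lambda Y-iY^\sharp)+\cdots,\\
E^{-1}\partial_*\psi&=z+\alpha+z^{-1}\big(\alpha^\flat+\partial\alpha+(\db\sigma)j\big)+\cdots,
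\end{align*}
so that $\partial_\lambda\Gamma=\psi i\,\partial Y-(\partial_*\psi)iY$. Integrating against $g$ gives the third line of \eqref{time}, and the coefficient of $z^{-1}$ gives the second.
\end{proof}

For any smooth solution of \eqref{weier}, writing $P=YA^{-1}X$ where $A$ is invertible, we have
\begin{equation}\label{logdet}
\partial\log\det A=[P]_1,\qquad \tfrac14\Delta\log\det A=\big|\sigma-[P]_2\big|^2-|\sigma|^2.
\end{equation}
Indeed $\partial_m\log\det A=2\Re\operatorname{tr}(A^{-1}\partial_mA)$ and the real part of the trace is cyclic, which gives the first formula. As $\Delta A=2(\db_*X)Y+2X\db Y=4X\sigma jY$, we also find
$$
\Delta\log\det A=8\Re(P\sigma j)-2\Re\big(P^2+(Pi)^2\big)=-8\Re\big(\overline\sigma[P]_2\big)+4\big|[P]_2\big|^2 .
$$

\begin{lem}\label{lelong}
Let $\tau\ge0$ be real analytic and not identically zero on a disc or on $\C$, and let $v$ be smooth and real. Suppose that $h=\frac14\Delta(\log\tau+v)\ge0$ wherever $\tau>0$. Then the zeros $\kappa$ of $\tau$ are isolated, they have even orders $2m_\kappa$, and in the sense of distributions
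$$
\tfrac14\Delta(\log\tau+v)=h+\pi\sum_\kappa m_\kappa\delta_\kappa.
$$
\end{lem}

\begin{proof}
The function $V=\log\tau+v$ is subharmonic, since the submean inequality is trivial at the zeros of $\tau$. The zero set is therefore polar. It is also real analytic, so it would contain an arc if it were not discrete. The orders are even because $\tau\ge0$. Finally, the mass of $\frac1{2\pi}\Delta V$ at $\kappa$ is the limit of $\max_{|k-\kappa|=r}V/\log r$ as $r\to0$ (see \cite[Section 3.7]{R}), which is $2m_\kappa$.
\end{proof}

\begin{lem}\label{test}
Let $\varphi$ be a test function. Then $\EE(\varphi)$ is finite, and there is a positive measure $\nu_\varphi$ of total mass $\|\varphi\|_2^2$ which equals $|\FF[\varphi]|^2$ away from $\EE(\varphi)$. In any of the reductions above with $(\varphi,0)\in O$, we have
\begin{equation}\label{nu}
\nu_\varphi=|\sigma|^2+\tfrac14\Delta\log\det A\quad\text{in the interior of }D.
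\end{equation}
\end{lem}

\begin{proof}
Perform the reduction at a boundary point of $\EE(\varphi)$. Then $\det A$ is not identically zero, and by \eqref{moutard} and \eqref{logdet} we can apply Lemma~\ref{lelong} with $\Delta v=4|\sigma|^2$ and $h=|s|^2$. Thus every boundary point of the compact set $\EE(\varphi)$ is isolated in it, and so the set is finite. In any reduction we have $a=\alpha-\partial\log\det A$. Subharmonic functions belong to $W^{1,1}_\loc$, so $a$ is locally integrable and $\nu_\varphi=-\db a$ is a positive measure satisfying \eqref{nu}. It equals $|s|^2$ away from $\EE(\varphi)$ by the case $d=0$ of Lemma~\ref{algebra}.

To find the total mass, let $p=e_{-k}\varphi$ and $w=\dzb^{-1}p$. By \eqref{parts} and \eqref{decay}, we have $\|\overline kw-p\|_4\to0$ as $k\to\infty$. As $(\I-\K_p^2)u_2=w$, Lemma~\ref{osc} gives $\|\overline ku_2-p\|_4\to0$. Hence $ka(k)\to-\|\varphi\|_2^2/\pi$ by \eqref{def}, and Green's formula on large discs gives $\nu_\varphi(\C)=\|\varphi\|_2^2$.
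\end{proof}

\section{Local Lipschitz continuity}

For a test function $q$ we write
$$
w=\dzb^{-1}[e_{-k}q],\qquad w^*=\partial_z^{-1}[e_{-k}q],\qquad \omega_q(k)=\|w(\cdot,k)\|_4+\|w^*(\cdot,k)\|_4 .
$$
Nachman, Regev and Tataru \cite[Corollary 2.2]{NRT} proved that
\begin{equation}\label{nrt}
\omega_q(k)^2\le C\|q\|_2\,\MM\widehat q(k),\quad\text{and hence}\quad\|\omega_q\|_4\le C\|q\|_2,
\end{equation}
where $\MM$ is the Hardy--Littlewood maximal operator. (They state the bound for $w$, and $w^*=\BB^{-1}w$.) Thus $w$ and $w^*$ are defined in $L^4(\C^2)$ for every $q\in L^2$, and \eqref{nrt} persists. For almost every $k\notin\EE(q)$, the unique solution of \eqref{scat} with $u-1\in L^4$ is
$$
u=1+(\I-\K_{e_{-k}q})^{-1}[wj].
$$
Substituting the equation for $u_1$ into \eqref{def} leads to
\begin{equation}\label{def2}
\FF[q](k)=\widehat q(k)+\frac1\pi\int w^*\,e_k\overline q\,u_2\,dz.
\end{equation}
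The integral converges absolutely, and we take \eqref{def2} as the definition of $\FF[q]$ on $\C\setminus\EE(q)$ for $q\in L^2$.

\begin{lem}\label{lip}
Suppose that $q$ and $\varphi$ have $L^2$ norm at most $R$, and that $(\I-\K_{e_{-k}q})^{-1}$ and $(\I-\K_{e_{-k}\varphi})^{-1}$ have norm at most $R$ for $k\in\Omega$. Then
$$
|\FF[q]-\widehat q\,|\le C_R\,\omega_q^2,\qquad|\FF[q]|\le C_R\,\MM\widehat q\qquad\text{a.e. on }\Omega,
$$
and
$$
\|\FF[q]-\FF[\varphi]\|_{L^2(\Omega)}+\|u_q-u_\varphi\|_{L^4(\C\times\Omega)}\le C_R\|q-\varphi\|_2 .
$$
\end{lem}

\begin{proof}
For almost every $k\in\Omega$ we have $\|u_q-1\|_4\le R\,\omega_q$, and by the resolvent identity $\|u_q-u_\varphi\|_4\le C_R(\omega_{q-\varphi}+\|q-\varphi\|_2\,\omega_q)$. The integral in \eqref{def2} is trilinear in $(w^*,q,u_2)\in L^4\times L^2\times L^4$, so the estimates follow from H\"older's inequality and \eqref{nrt}.
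\end{proof}

By Lemma~\ref{osc}, this applies whenever $\Omega$ is closed and disjoint from $\EE(q)$, and $\varphi$ is close to $q$. The ingredients of the reduction behave continuously even at the exceptional points.

\begin{lem}\label{cont}
The map $(\varphi,\lambda)\mapsto(A,X,Y,\sigma)$ extends continuously to $O$, with values in $C(D)\times L^4(D)\times L^4(D)\times L^2(D)$. The equations \eqref{weier} hold in the sense of distributions, and
\begin{equation}\label{moutard2}
\FF[\varphi^\lambda]=\sigma-[YA^{-1}X]_2\quad\text{a.e. on }\{\det A>0\}.
\end{equation}
Taking $O$ bounded, for test functions we also have
\begin{equation}\label{strich}
\|\sigma\|_{L^4(D)}^2+\|\partial\alpha\|_{L^2(\frac12D)}\le C\big(1+\|\widehat{\varphi^\lambda}\|_4^2\big).
\end{equation}
\end{lem}

\begin{proof}
Let $w$ and $w^*$ be associated with $\varphi^\lambda$. As functions of $k\in D$ with values in $L^4$, the row $H$ depends continuously on $(\varphi,\lambda)$ in the uniform norm, while $w$, $w^*$ and
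$$
\wt u-1=(\I-\wt\K)^{-1}\big[wj+\dzb^{-1}[F]\,\ell1\big]
$$
do so in the $L^4$ norm. This deals with $A$ and $X$. For test functions, $\pi Y=\int\dzb H$ and $\pi(\alpha+\sigma j)=\int\dzb\wt u$. Using that $\int pj\,\dzb^{-1}h=-\int w^*jh$, we obtain
\begin{align*}
\pi Y&=\int FA-\int w^*j\,(pjH+FA),\\
\pi(\alpha+\sigma j)&=\pi\widehat{\varphi^\lambda}\,j-\int p\overline w+\int FX-\int w^*j\,\big(pj(\wt u-1)+FX\big).
\end{align*}
The term $\int p\overline w$ does not contribute to $\sigma$. H\"older's inequality therefore gives the continuity of $Y$ and $\sigma$, together with $|\sigma|\le C(1+\MM\widehat{\varphi^\lambda})$. We can then pass to the limit in \eqref{weier} and, by Lemma~\ref{lip}, in \eqref{moutard2}.

By the linear Plancherel identity, $\int p\overline w=\int|\widehat{\varphi^\lambda}(\kappa)|^2(k-\kappa)^{-1}d\kappa$, so $\alpha$ is bounded in $L^1(D)$. As $\db\alpha=-|\sigma|^2$, the interior estimate for $\db$ completes the proof of \eqref{strich}.
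\end{proof}

\section{Rescaling at an exceptional point}

We begin with the limiting objects. A \emph{polynomial triple} of size $d\ge0$ is a solution $(X,Y,B)$ of \eqref{weier} on $\C$, with $\sigma=0$ and $B$ in place of $A$, of the following kind. The entries of the column $X$ are $d$ polynomials $\sum c_mk^m$ that are linearly independent over $\HH$ on the left, and the entries of the row $Y$ are $d$ polynomials $\sum k^mc_m$ that are linearly independent on the right. To such a triple we associate
$$
\tau=\det B,\qquad b=-[YB^{-1}X]_2,
$$
with $\tau=1$ and $b=0$ if $d=0$. A \emph{lump} is a nonzero function $b$ of this form. The class of lumps is invariant under $b\mapsto c_2\overline{c_1}\,b(c_1c_2k+c_3)$ for complex constants with $c_1c_2\neq0$; to see this, change variables and replace $X,Y$ by $Xc_1,c_2Y$.

Replacing the triple by $(GX,YR,GBR)$, with $G$ and $R$ constant and invertible, leaves $b$ unchanged and multiplies $\tau$ by a constant. We may thus assume that the entries of $X$ and $Y$ are monic, with degrees $\xi_1<\dots<\xi_d$ and $\eta_1<\dots<\eta_d$. We call
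$$
N=\sum_{l=1}^d(\xi_l+\eta_l+1)\ge d^2
$$
the \emph{degree} of the triple. If $N=1$, then $X=Y=1$ and $B=k+c$, so that $b$ is either zero or the soliton $Q$, up to translation, dilation and phase.

\begin{lem}\label{lumps}
For a polynomial triple of degree $N$, the function $\tau$ has finitely many zeros, and
$$
\tfrac14\Delta\log\tau=|b|^2+\pi\sum_{\tau(\kappa)=0}m_\kappa\delta_\kappa
$$
with positive integers $m_\kappa$. This measure has total mass $\pi N$, so that $\|b\|_2^2\in\pi\mathbb{Z}$. If it is concentrated at the origin and $B(0)=0$, then we may take $X_l=k^{\xi_l}$ and $Y_l=k^{\eta_l}$.
\end{lem}

\begin{proof}
As $k\to\infty$, we have $k^{-\xi_l}B_{lm}k^{-\eta_m-1}\to(\xi_l+\eta_m+1)^{-1}$. The limit is a Cauchy matrix, which is invertible, so $\tau/|k|^{2N}$ has a positive limit. The first assertions now follow from \eqref{logdet}, Lemma~\ref{lelong} and Jensen's formula.

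For the last one, we choose instead bases with orders of vanishing $\xi_1'<\dots<\xi_d'$ and $\eta'_1<\dots<\eta'_d$ at the origin, and with lowest coefficients equal to one. As $B(0)=0$, the same argument shows that $m_0=\sum(\xi_l'+\eta_l'+1)$. In the span of the entries of $X$, the polynomials of degree at most $\xi_l$ form a space of dimension $l$, and those vanishing to order at least $\xi_l'$ form a space of dimension $d-l+1$. These spaces have a nonzero element in common. Hence $\xi_l'\le\xi_l$, and in the case of equality that element is a monomial. The same holds for $Y$, and $m_0=N$ forces equality throughout.
\end{proof}

For the rest of the section, we fix $q\in L^2$, a boundary point $k_0$ of $\EE(q)$, and a reduction at $k_0$. We consider sequences
\begin{equation}\label{seq}
(\varphi_n,\lambda_n)\to(q,0),\qquad k_n\to k_0,\qquad r_n\downarrow0,
\end{equation}
and write $A_n,X_n,Y_n,\sigma_n$ for the objects attached to $(\varphi_n,\lambda_n)$. The disc of radius $r$ about the origin is denoted by $D_r$. As $\sigma_n$ converges in $L^2(D)$, we have
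\begin{equation}\label{small}
\wt\sigma_n:=r_n\sigma_n(k_n+r_n\cdot)\to0\quad\text{in }L^2_\loc .
\end{equation}

\begin{lem}\label{doubling}
There is an integer $N_0$ with the following property. For any sequences \eqref{seq} and any nonzero $c_n\in\HH^d$, the functions $Y_n(k_n+r_n\cdot)c_n$ are eventually nonzero in $L^4(D_1)$. Once normalised in that space, they have a subsequence converging in $L^5_\loc$ to a polynomial of degree at most $N_0$. The same holds for $X_n$, with left and right exchanged.
\end{lem}

\begin{proof}
Consider first $(\varphi,\lambda)=(q,0)$. If $Yc$ vanished on a disc about $k_0$ for some $c\ne0$, then by \eqref{weier} and \eqref{zeros} so would $Ac$, and $k_0$ would be an interior point of $\EE(q)$. Thus the entries of $Y$ are independent on every such disc.

Fix $\rho$ such that $k_0+D_{4\rho}\subset D$ and the $L^2$ norm of $\sigma$ on this disc is less than a small absolute constant. For $c\neq 0$ let $y=Y_n(k_n+\cdot)c$ and $\Phi(r)=\|y\|_{L^4(D_r)}$. By the independence and Lemma~\ref{cont}, there is a constant $\Theta$, not depending on the sequences or on $c$, such that $0<\Phi(3\rho)\le\Theta\Phi(\rho)$ for large $n$.

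Given $r\le\rho$, let $\phi$ be a cutoff supported in $D_{3\rho}\setminus D_{r/2}$, equal to one on $D_{2\rho}\setminus D_r$, with $\|\nabla\phi\|_2\le C$. We apply the inequality $\|h\|_4\le C\|\db h\|_{4/3}$ to $h=k^{-N_0}\phi y$, for which
$$
|\db h|\le|\sigma_n(k_n+\cdot)||h|+|k|^{-N_0}|\nabla\phi||y|.
$$
The first term can be absorbed, and we obtain
$$
t^{-N_0}\Phi(t)\le C_0(r/2)^{-N_0}\Phi(r)+C_0(2\rho)^{-N_0}\Phi(3\rho),\qquad r\le t\le\rho,
$$
with an absolute constant $C_0$. Choose $N_0$ with $2^{N_0}\ge2C_0\Theta$, so that the last term is at most $\frac12\rho^{-N_0}\Phi(\rho)$. Using the inequality first with $t=\rho$, and then in general, we find that
$$
\Phi(t)\le2C_0(2t/r)^{N_0}\Phi(r),\qquad r\le t\le\rho.
$$

In particular $\Phi(r_n)>0$, and for each $R\ge1$ the normalised functions $y_n$ eventually satisfy $\|y_n\|_{L^4(D_R)}\le CR^{N_0}$. For any test function $\phi$,
$$
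(\I-\K_{\wt\sigma_n})[\phi y_n]=\db^{-1}\big[(\db\phi)y_n\big],
$$
where $\wt\sigma_n$ is restricted to the support of $\phi$. The right-hand sides are precompact in $L^4\cap L^5$, and by \eqref{small} the norm of $\K_{\wt\sigma_n}$ tends to zero on $L^4$ and on $L^5$. By Neumann series and a diagonal argument, a subsequence of $y_n$ converges in $L^5_\loc$. The limit is entire, and so it is a polynomial of degree at most $N_0$. The argument for $X_n$ is symmetric.
\end{proof}

\begin{lem}\label{key}
For any sequences \eqref{seq}, there are a subsequence, a polynomial triple and constants $\gamma_n>0$ such that
\begin{align*}
\gamma_n\det A_n(k_n+r_n\cdot)&\to\tau\quad\text{locally uniformly},\\
r_n\FF[\varphi_n^{\lambda_n}](k_n+r_n\cdot)&\to b\quad\text{in }L^2_\loc(\{\tau>0\}).
\end{align*}
If $A_n(k_n)=0$ for all $n$, then the triple has size $d$ and $B(0)=0$.
\end{lem}

\begin{proof}
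For invertible matrices $G_n$ and $R_n$, put
\begin{equation}\label{normal}
\begin{gathered}
\wt X_n=G_nX_n(k_n+r_n\cdot),\qquad\wt Y_n=Y_n(k_n+r_n\cdot)R_n,\\
\wt A_n=r_n^{-1}G_nA_n(k_n+r_n\cdot)R_n.
\end{gathered}
\end{equation}
These satisfy \eqref{weier} with $\wt\sigma_n$, and by \eqref{moutard2} the rescaled transform is $\wt\sigma_n-[\wt Y_n\wt A_n^{-1}\wt X_n]_2$. We choose the matrices so that each entry of $\wt X_n$ and of $\wt Y_n$ has norm one in $L^4(D_1)$ and lies at distance one from the span of the preceding entries. By Lemma~\ref{doubling}, along a subsequence $\wt X_n$ and $\wt Y_n$ converge in $L^5_\loc$ to independent polynomials. Then $\nabla\wt A_n$ converges in $L^{5/2}_\loc$, so $\wt A_n-\wt A_n(0)$ converges locally uniformly by Morrey's inequality. If $\wt A_n(0)=0$, this completes the proof.

In general we use the singular value decomposition. Multiplying $G_n$ and $R_n$ by unitary matrices, which we can assume to converge, we arrange that $\wt A_n(0)$ is diagonal with entries $\mu_{l,n}\ge0$. We can also assume that $\mu_{l,n}$ converges for $l\le d'$ and tends to infinity for $l>d'$. Let $J_n$ be diagonal, with entries $1$ for $l\le d'$ and $\mu_{l,n}^{-1}$ for $l>d'$. Then
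$$
J_n\wt A_n\to\begin{pmatrix}B&*\\0&\I\end{pmatrix},\qquad J_n\wt X_n\to\begin{pmatrix}X\\0\end{pmatrix},\qquad\wt Y_n\to\begin{pmatrix}Y&*\end{pmatrix},
$$
where $(X,Y,B)$ is a polynomial triple of size $d'$. Thus $\det(J_n\wt A_n)\to\tau$, and $\wt Y_n(J_n\wt A_n)^{-1}J_n\wt X_n\to YB^{-1}X$ in $L^2_\loc(\{\tau>0\})$.
\end{proof}

\section{The Plancherel identity for square integrable functions}

By a \emph{frame} we mean a sequence $(k_n,r_n)$ with $r_n>0$ and $r_n\to0$. In a frame, functions $h_n$ are rescaled to $r_nh_n(k_n+r_n\cdot)$, and measures $\nu_n$ to $\nu_n(k_n+r_n\,\cdot)$.

\begin{thm}\label{planch}
Let $q\in L^2$. Then $\EE(q)$ is finite, $\FF[q]\in L^2$, and there are positive integers $N_q(k)$ such that
$$
\|q\|_2^2=\|\FF[q]\|_2^2+\pi\sum_{k\in\EE(q)}N_q(k).
$$
If the kernel at $k$ has quaternionic dimension $d$, then $N_q(k)\ge d^2$. Moreover, the measure
$$
\nu_q=|\FF[q]|^2+\pi\sum_{k\in\EE(q)}N_q(k)\,\delta_k
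$$
depends continuously on $q\in L^2$, with respect to weak convergence of measures.
\end{thm}

\begin{proof}
Take test functions $\varphi_n\to q$, and consider the measures $\nu_{\varphi_n}$ of Lemma~\ref{test}. By Lemmas~\ref{osc} and~\ref{lip}, outside any neighbourhood of the compact set $\EE(q)$ they are eventually given by the densities $|\FF[\varphi_n]|^2$, and these converge there in $L^1$ to $|\FF[q]|^2$. A subsequence thus converges weakly to a measure $\nu$, of total mass $\|q\|_2^2$, which equals $|\FF[q]|^2$ away from $\EE(q)$.

Let $k_0$ be a boundary point of $\EE(q)$, and perform the reduction there. By \eqref{nu} and Lemma~\ref{cont},
\begin{equation}\label{star}
\int\phi\,d\nu=\int\phi\,|\sigma|^2+\frac14\int\Delta\phi\,\log\det A
\end{equation}
for all test functions $\phi$ in the interior of $D$ such that $\det A>0$ on the support of $\Delta\phi$. We apply Lemma~\ref{key} with the constant sequences $(q,0)$ and $k_0$, and with any $r_n\downarrow0$. This yields a triple of size $d\ge1$ and some degree $N\ge d^2$.

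Now use \eqref{star} with $\phi((\cdot-k_0)/r_n)$, where $\phi$ is a test function that is constant near each of the finitely many zeros of $\tau$. By \eqref{small} and Lemma~\ref{key}, the right-hand side tends to $\frac14\int\Delta\phi\log\tau$. Such functions $\phi$ are uniformly dense in $C_c$, so the rescalings of $\nu$ converge vaguely to $\frac14\Delta\log\tau$. On the other hand $\nu$ is a fixed finite measure, so its rescalings converge to $\nu(\{k_0\})\delta_0$. By Lemma~\ref{lumps},
\begin{equation}\label{atom}
\tfrac14\Delta\log\tau=\nu(\{k_0\})\,\delta_0=\pi N\delta_0 .
\end{equation}

It follows that $\EE(q)$ has at most $\|q\|_2^2/\pi$ boundary points. Being compact, it is therefore finite and equal to its boundary. Setting $N_q(k_0)=N$ we obtain $\nu=\nu_q$, and with it the identity. By \eqref{star}, with $\phi$ equal to one near $k_0$, the integer $N_q(k_0)$ does not depend on the approximating sequence. Hence $\nu_{\varphi_n}\to\nu_q$ for all test functions $\varphi_n\to q$, and the continuity on $L^2$ follows by density.
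\end{proof}

\begin{rem}
The theorem also yields the inversion formula: if $\EE(q)=\emptyset$ and $s=\FF[q]$, then $\EE(\overline s)=\emptyset$ and $q=\overline{\FF[\overline s]}$. Indeed, the first equation of \eqref{dual} says that $(u_1,e_{-k}\overline{u_2})$ solves \eqref{scat} with $z$ and $k$ exchanged and with potential $\overline s$. By Lemma~\ref{lip} this persists for all $L^2$ potentials, away from the exceptional set. As $u-1\in L^4(\C^2)$, the pair is the scattering solution of $\overline s$ for almost every $z$. Repeating the argument, $u$ solves \eqref{scat} with potential $\overline{\FF[\overline s]}$, which must then be $q$. Thus $\|\FF[\overline s]\|_2=\|q\|_2=\|s\|_2$, and there is no mass left for exceptional points of $\overline s$.
\end{rem}

By continuity, \eqref{star} now holds with $\nu=\nu_{\varphi^\lambda}$ for all $(\varphi,\lambda)\in O$. The argument that followed it shows that, whenever $\gamma_n\det A_n(k_n+r_n\cdot)\to\tau$ as in Lemma~\ref{key},
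\begin{equation}\label{vague}
\text{the rescalings of }\nu_{\varphi_n^{\lambda_n}}\text{ converge vaguely to }\tfrac14\Delta\log\tau.
\end{equation}
This allows us to describe exactly how $\FF$ fails to be continuous. We say that two frames are \emph{orthogonal} if $r_n/r_n'+r_n'/r_n+|k_n-k_n'|/r_n\to\infty$.

\begin{thm}\label{bubbles}
Let $q_n\to q$ in $L^2$, with $\EE(q_n)=\emptyset$. Then, along a subsequence,
$$
\FF[q_n]=\FF[q]+\sum_{l=1}^J\frac1{r_{l,n}}\,b_l\Big(\frac{\cdot-k_{l,n}}{r_{l,n}}\Big)+o(1)\quad\text{in }L^2,
$$
where the $b_l$ are lumps, the frames $(k_{l,n},r_{l,n})$ are pairwise orthogonal, and $k_{l,n}\to k_l\in\EE(q)$. The masses of the lumps with $k_l=k$ add up to $\pi N_q(k)$.
\end{thm}

\begin{proof}
Call a bounded sequence $h_n$ in $L^2$ \emph{admissible} if it has the following two properties. First, it tends to zero in $L^2$ outside every neighbourhood of $\EE(q)$. Second, for every subsequence and every frame, there is a further subsequence along which the rescalings $\wt h_n$ converge locally in measure to a function $b$ that is a lump or zero, and $|\wt h_n|^2$ converges vaguely to $|b|^2$ plus point masses with weights in $\pi\mathbb{Z}$. The sequence $\FF[q_n]-\FF[q]$ is admissible, by Lemmas~\ref{lip}, \ref{lumps} and~\ref{key}, and \eqref{vague}.

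Suppose that $h_n$ is admissible and, passing to a subsequence, that $\|h_n\|_2^2\to\mu>0$. We select a frame as in Brezis and Coron \cite{BrC}. Fix $0<\varepsilon<\min\{\pi,\mu/\#\EE(q)\}$, and choose $k_n$ and $r_n$ so that
$$
\int_{k_n+D_{r_n}}|h_n|^2=\sup_{k\in\C}\int_{k+D_{r_n}}|h_n|^2=\varepsilon.
$$
By the first property, $r_n\to0$ and we can assume that $k_n$ converges to a point of $\EE(q)$. In this frame any point mass has weight at most $\varepsilon<\pi$, so there are none. Thus $\int_{D_1}|b|^2=\varepsilon$, and $b$ is a lump.

Let $\beta_n=r_n^{-1}b((\cdot-k_n)/r_n)$. The functions $|\wt h_n-b|$ are bounded in $L^2$ and tend to zero locally in measure, so they tend to zero weakly. Therefore
\begin{equation}\label{pyth}
|h_n|^2-|\beta_n|^2-|h_n-\beta_n|^2\to0\quad\text{in }L^1.
\end{equation}
We claim that $h_n-\beta_n$ is admissible. Consider another frame. Along a subsequence, either its parameters converge relative to $(k_n,r_n)$, or it is orthogonal to $(k_n,r_n)$. In the first case the rescalings of $\beta_n$ converge in $L^2$ to the limit of the rescalings of $h_n$, so the new limit is zero. In the second case they tend to zero locally in measure, and a subsequence of their squared moduli converges vaguely to zero or to a point mass of weight $\|b\|_2^2\in\pi\mathbb{Z}$. In both cases the claim follows from \eqref{pyth}.

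Each such step lowers the limiting mass by at least $\pi$, so after finitely many steps the remainder tends to zero. At every step, the remainder has limit zero in all the frames already used, so that along a subsequence the next frame is orthogonal to them. The last assertion follows from the weak convergence of $|\FF[q_n]|^2$ to $\nu_q$.
\end{proof}

\section{Resolution into lumps}

By a solution of \eqref{ds} on an interval we mean a distributional solution in $C_tL^2_z\cap L^4_{t,\loc}L^4_z$. The nonlinearity then lies in $L^{4/3}_{t,\loc}L^{4/3}_z$, so this is equivalent to the Duhamel formulation. Ghidaglia and Saut \cite{GS} proved that each $q_0\in L^2$ has a unique solution on a maximal interval $[0,T)$. As $\widehat{q^\lambda}=\U(\lambda)\widehat q$, the Strichartz estimate can be written as
\begin{equation}\label{str}
\int_\R\big\|\widehat{q^\lambda}\big\|_4^4\,d\lambda\le C\|q\|_2^4 .
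\end{equation}
The following analogue of \eqref{linear} combines the inverse scattering method with the pseudoconformal symmetry used in \cite{O}. Note that $q_0$ is allowed to have exceptional points.

\begin{lem}\label{formula}
Let $q_0\in L^2$. Then $T=\inf\{t>0:\EE(q_0^{1/4t})\ne\emptyset\}$, the infimum is attained if it is finite, and
$$
q(t)=\T_t\,\FF\big[q_0^{1/4t}\big],\qquad0<t<T.
$$
\end{lem}

\begin{proof}
Let $T_0$ denote the infimum. By Lemma~\ref{osc} it is positive, and it is attained if finite because the absence of exceptional points is an open condition. Fix $t_1<T_0$, and let $s(\lambda)=\FF[q_0^\lambda]$ for $\lambda\ge1/4t_1$. If $\varphi_n\to q_0$ are test functions, then for large $n$ Lemma~\ref{lip} applies to $\varphi_n^\lambda$ and $q_0^\lambda$ with $\Omega=\C$, uniformly in these $\lambda$. Thus $s_n(\lambda)=\FF[\varphi_n^\lambda]$ converges to $s(\lambda)$ in $L^2$, uniformly in $\lambda$, and $s$ is continuous in $\lambda$. By \eqref{str}, $s$ and $s_n$ are bounded in $L^4_{\lambda,k}$.

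Each $s_n$ satisfies \eqref{dsk} with $\alpha=a$. As $\db a=-|s_n|^2$ and $a$ vanishes at infinity, we have $\partial a=-\BB[|s_n|^2]$. Hence $s_n$ solves \eqref{ds} in the variables $(\lambda,k)$. By interpolation $s_n\to s$ in $L^3_{\lambda,\loc}L^3_k$, so $s$ also solves \eqref{ds}.

Now put $\wt q(t)=\T_ts(1/4t)$. The left-hand side of \eqref{ds} for $\wt q$ equals $-(4t^2)^{-1}\T_t$ applied to the left-hand side for $s$. For the linear terms this follows from \eqref{linear}, and for the nonlinear term from the fact that $\BB$ changes sign under rotation by a right angle. The change of variables preserves the $L^2$ norm and the space--time $L^4$ norm. By \eqref{decay}, \eqref{nrt} and density, $\|\omega_{q_0^\lambda}\|_4\to0$ as $\lambda\to\infty$. Lemma~\ref{lip} and \eqref{linear} then give $\|\wt q(t)-\U(t)q_0\|_2\to0$ as $t\downarrow0$. By uniqueness, $\wt q=q$ on $[0,t_1]$, and so $T\ge T_0$.

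If $T_0<\infty$, then by Theorem~\ref{planch} the weak limit of $|s(\lambda)|^2$ as $\lambda\downarrow1/4T_0$ has an atom. Thus $q(t)$ has no limit in $L^2$ as $t\uparrow T_0$, and $T=T_0$.
\end{proof}

It remains to locate the lumps. For polynomial triples, with a prime denoting the derivative of a polynomial, the equations \eqref{time} with $\sigma=\alpha=0$ become
\begin{equation}\label{free}
\partial_tX=-X''i,\qquad\partial_tY=iY'',\qquad\partial_tB=XiY'-X'iY.
\end{equation}
They are compatible with \eqref{weier} and preserve the degree $N$. If at $t=0$ we have $X_l=k^{\xi_l}$, $Y_l=k^{\eta_l}$ and $B(0)=0$, then $B$ remains a $d\times d$ matrix of complex polynomials in $k$. We denote its ordinary determinant at $t=1$ by $W_{\xi,\eta}$. This polynomial has degree $N$, and $\tau=|W_{\xi,\eta}|^2$. There are only finitely many such polynomials of each degree. (By Giambelli's formula they are Wronskians of Hermite polynomials in a rescaled variable, but we will not need this.)

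\begin{lem}\label{pattern}
Let $q\in L^2$ and $k_0\in\EE(q)$. There is a polynomial $W=W_{\xi,\eta}$ of degree $N_q(k_0)$ such that, as $\lambda\downarrow0$,
$$
\nu_{q^\lambda}\big(k_0+\sqrt\lambda\,\cdot\big)\to\pi\sum_{W(\kappa)=0}\delta_\kappa
$$
vaguely, where the zeros are counted with multiplicity.
\end{lem}

\begin{proof}
The left-hand side is continuous in $\lambda$ and has bounded mass, so its set of limit points is connected. As there are finitely many candidates for the limit, it suffices to show that any $\lambda_n\downarrow0$ has a subsequence along which the conclusion holds for some $W$.

Let $r_n=\sqrt{\lambda_n}$, and apply Lemma~\ref{key} with the constant sequences $(q,0)$ and $k_0$. By \eqref{atom} and Lemma~\ref{lumps}, we can choose $G_n$ and $R_n$ so that the limiting triple has $X_l=k^{\xi_l}$, $Y_l=k^{\eta_l}$, $B(0)=0$ and degree $N_q(k_0)$. Let $(X,Y,B)(t)$ be its evolution under \eqref{free}. With these same matrices, we define $\wt X_n(t)$, $\wt Y_n(t)$ and $\wt A_n(t)$ by applying \eqref{normal} to the objects attached to $(q,\lambda_nt)$, for $0\le t\le1$. By \eqref{vague}, it is enough to prove that $\wt A_n(1)\to B(1)$ locally uniformly.

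By Lemma~\ref{cont}, we may replace $q$ by test functions $\varphi_n$ that converge to it so quickly that $\wt X_n$, $\wt Y_n$ and $\wt A_n$ change by $o(1)$ at $t=0$ and $t=1$. These functions then satisfy \eqref{weier} and \eqref{time} in the variables $(k,t)$, with rescaled coefficients $\wt\sigma_n$ and $\wt\alpha_n$. By \eqref{strich} and \eqref{str}, for each $R$,
\begin{equation}\label{errors}
\int_0^1\!\!\int_{D_R}\big(|\wt\sigma_n|^4+|\partial\wt\alpha_n|^2\big)\le C\int_0^{\lambda_n}\big(1+\|\widehat{\varphi_n^\lambda}\|_4^4\big)\,d\lambda\to0 .
\end{equation}

Choose complex test functions $\phi_m$ in $D_1$ with $\int\phi_mk^l=\delta_{lm}$ for $0\le l,m\le N_0$. For an entry $y$ of $\wt Y_n$, put $c_m(t)=\int\phi_my(t)$ and $y^\circ=\sum k^mc_m$. Lemma~\ref{doubling}, applied along arbitrary sequences of times, shows that for each $R$
$$
\|y-y^\circ\|_{L^5(D_R)}=o(1)\,|c(t)|,
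$$
uniformly in $t$. As $\db y=\wt\sigma_njy$, the interior estimate for $\db$ gives
$$
\|\nabla(y-y^\circ)\|_{L^2(D_1)}\le\big(C\|\wt\sigma_n(t)\|_{L^4(D_2)}+o(1)\big)|c(t)|.
$$
We integrate the second line of \eqref{time} against $\phi_m$. After an integration by parts, the terms involving $\wt\sigma_n$ and $\wt\alpha_n$ are bounded by a constant multiple of
$$
\int_{D_1}\big(|\wt\sigma_n||y|+|\wt\sigma_n||\nabla y|+|\partial\wt\alpha_n||y|\big).
$$
Setting $c_m=0$ for $m>N_0$, we obtain
$$
\big|\partial_tc_m-i(m+2)(m+1)c_{m+2}\big|\le\varepsilon_n(t)\,|c(t)|,
$$
where $\varepsilon_n\to0$ in $L^1(0,1)$ by \eqref{errors}. By Gr\"onwall's inequality, it follows that $\wt Y_n\to Y$ in $L^\infty_tL^5_\loc$ and in $L^1_tW^{1,2}(D_1)$.

The same argument applies to $\wt X_n$, using the first line of \eqref{time} and $\db_*^2X=\db_*(X\sigma j)$. The third line now shows that the mean of $\wt A_n(1)$ over $D_1$ tends to that of $B(1)$. The gradients converge in $L^{5/2}_\loc$ by \eqref{weier}, and so we are done.
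\end{proof}

\begin{thm}\label{resolution}
Let $q_0\in L^2$, and let $q$ be the solution of \eqref{ds}, with lifespan $T\in(0,\infty]$. With the convention $1/\infty=0$, define $q_T$, $q_+$ and $\Lambda$ by
$$
q_T=q_0^{1/4T},\qquad\widehat{q_+^{1/4T}}=\FF[q_T],\qquad\Lambda(t)=\sqrt{t(1-t/T)}.
$$
For $k\in\EE(q_T)$, let $W_k$ be the polynomial of Lemma~\ref{pattern}. Then every sequence $t_n\uparrow T$ has a subsequence along which
$$
q(t_n)=\U(t_n)q_++\sum_{l=1}^J\frac{e_{k_l}(\cdot-z_{l,n})}{\rho_{l,n}}\,b_l\Big(\frac{\cdot-z_{l,n}}{\rho_{l,n}}\Big)+o(1)\quad\text{in }L^2 .
$$
Here the $b_l$ are lumps, the parameters $(z_{l,n},\rho_{l,n})$ are pairwise orthogonal, and
$$
\rho_{l,n}=o\big(\Lambda(t_n)\big),\qquad z_{l,n}=-2it_nk_l-i\Lambda(t_n)\big(\kappa_l+o(1)\big),
$$
with $k_l\in\EE(q_T)$ and $W_{k_l}(\kappa_l)=0$. The masses of the lumps with $(k_l,\kappa_l)=(k,\kappa)$ add up to $\pi$ times the multiplicity of $\kappa$ as a zero of $W_k$. If that zero is simple, then the lump is $Q$, up to translation, dilation and phase. Moreover:
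\begin{enumerate}
\item[(i)] If $T<\infty$, then as $t\uparrow T$ the solution converges to $\U(T)q_+$ in $L^2$ outside every neighbourhood of the finite nonempty set $-2iT\,\EE(q_T)$, and
$$
|q(t)|^2\rightharpoonup|\U(T)q_+|^2+\pi\sum_{k\in\EE(q_T)}N_{q_T}(k)\,\delta_{-2iTk}.
$$
\item[(ii)] If $T=\infty$, then the solution scatters if and only if $\EE(q_0)=\emptyset$.
\end{enumerate}
\end{thm}

\begin{proof}
Put $\lambda_n=1/4t_n-1/4T$, so that $2t_n\sqrt{\lambda_n}=\Lambda(t_n)$. By Lemma~\ref{formula} we have $q(t_n)=\T_{t_n}\FF[q_T^{\lambda_n}]$, and Theorem~\ref{bubbles} applies to the sequence $q_T^{\lambda_n}\to q_T$.

The lumps attached to $k\in\EE(q_T)$ have total mass $\pi N_{q_T}(k)$. In the frame $(k,\sqrt{\lambda_n})$ the other terms of the decomposition tend to zero in $L^2_\loc$, while by Lemma~\ref{pattern} this same mass concentrates at the zeros of $W_k$. Hence, along a subsequence,
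$$
r_{l,n}=o\big(\sqrt{\lambda_n}\big),\qquad k_{l,n}=k_l+\sqrt{\lambda_n}\,\big(\kappa_l+o(1)\big),
$$
and the masses are distributed as claimed. By orthogonality, $b_l$ is the limit given by Lemma~\ref{key} in its own frame. If $\kappa_l$ is simple, then the limit in \eqref{vague} has mass at most $\pi$, so the triple has degree one and $b_l$ is a soliton.

We now apply the isometry $\T_{t_n}$, and set $z_{l,n}=-2it_nk_{l,n}$ and $\rho_{l,n}=2t_nr_{l,n}$. By \eqref{linear}, $\T_{t_n}\FF[q_T]=\U(t_n)q_++o(1)$. Each lump is rotated, rescaled, and multiplied by $e^{i(z^2+\overline z^2)/4t_n}$. As $\Lambda(t)^2\le t$, this factor equals
$$
e^{i\theta_{l,n}}e_{k_l}(z-z_{l,n})+o(1)\quad\text{for }|z-z_{l,n}|\le R\rho_{l,n},
$$
with real constants $\theta_{l,n}$, for each $R$. We can assume that $e^{i\theta_{l,n}}$ converges, and absorb its limit and the rotation into $b_l$. This proves the decomposition.

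Assertion (i) follows from Lemmas~\ref{formula} and~\ref{lip} and the continuity in Theorem~\ref{planch}. For (ii), by \eqref{linear} scattering is equivalent to the convergence of $\FF[q_0^\lambda]$ in $L^2$ as $\lambda\downarrow0$. This holds if $\EE(q_0)=\emptyset$, by Lemma~\ref{lip}, and otherwise it fails because $\nu_{q_0}$ has an atom.
\end{proof}

\begin{rem}
The polynomials $W_{\xi,\eta}$ of degree one or two are $k$ and $\frac12k^2\pm i$, which have simple zeros. Thus every solution of mass less than $3\pi$ resolves into a linear wave and copies of $Q$. This confirms the profile predicted in \cite{KS} in that range of masses. We make no claim about the rate predicted there.
\end{rem}

\section{A solution that does not resolve into solitary waves}

By a solitary wave profile we mean a function $S\in L^2\cap L^4$ such that $e^{i\omega t}S(z-vt)$ solves \eqref{ds} for some $\omega\in\R$ and $v\in\C$. This class is invariant under the group generated by phases, translations, dilations and modulations. Resolution into solitary waves along $t_n\to\infty$ would mean that
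\begin{equation}\label{naive}
q(t_n)=\U(t_n)q_++\sum_{l=1}^Jg_{l,n}S_l+o(1)\quad\text{in }L^2,
\end{equation}
for some $q_+\in L^2$, solitary wave profiles $S_l$, and elements $g_{l,n}$ of the group such that $g_{l,n}^{-1}g_{m,n}\to\infty$ for $l\ne m$.

In this section polynomial triples are functions of $z$, and $\partial,\db$ act on $z$. The next lemma is the binary Darboux, or Moutard, transformation of the zero solution \cite{MS,T}. We include the calculation to fix the signs.

\begin{lem}\label{darboux}
If a polynomial triple of size one evolves by \eqref{free}, then wherever $\tau>0$,
$$
i\partial_tb+(\partial^2+\db^2)b+4b\Re\partial^2\log\tau=0 .
$$
\end{lem}

\begin{proof}
Represent $h_1+h_2j$ by the matrix with rows $(h_1,h_2)$ and $(-\overline{h_2},\overline{h_1})$. Let $x_1,x_2$ be the columns of $X$ and $y_1,y_2$ the rows of $Y$. Then $x_1,y_1$ are holomorphic, $x_2,y_2$ are antiholomorphic, $\partial B=x_1y_1$ and $\db B=x_2y_2$. Put $P_{lm}=y_lB^{-1}x_m$, so that $b=-P_{12}$ and $P_{11}=\overline{P_{22}}=\partial\log\tau$. By \eqref{free}, $-i\partial_tP_{12}$ is the sum of
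$$
y_1''B^{-1}x_2-P_{11}\,y_1'B^{-1}x_2+y_1B^{-1}x_1'\,P_{12}
$$
and
$$
y_1B^{-1}x_2''-y_1B^{-1}x_2'\,P_{22}+P_{12}\,y_2'B^{-1}x_2 .
$$
We have $\partial P_{12}=y_1'B^{-1}x_2-P_{11}P_{12}$ and $\partial P_{11}=y_1'B^{-1}x_1+y_1B^{-1}x_1'-P_{11}^2$. Differentiating once more, we see that the first expression is $\partial^2P_{12}+2P_{12}\partial P_{11}$. In the same way the second is $\db^2P_{12}+2P_{12}\db P_{22}$.
\end{proof}

\begin{thm}\label{example}
There is a smooth global solution of \eqref{ds}, of mass $5\pi$, for which \eqref{naive} does not hold along any sequence $t_n\to\infty$.
\end{thm}

\begin{proof}
Let $B_\infty=\frac13z^3+\overline z+\frac12(\overline z^2-z^2)j$, which parametrises Enneper's minimal surface. Then $(z+j,\,z-j,\,B_\infty)$ is a polynomial triple of degree three, and it is stationary under \eqref{free}. Its associated functions are
$$
\tau_\infty=\big|\tfrac13z^3+\overline z\big|^2+(\Im z^2)^2,\qquad b_\infty=-i\,\frac{(1+\frac13|z|^2)\Im z^2}{\tau_\infty}.
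$$
The only zero of $\tau_\infty$ is the origin, and it has order two. By Lemma~\ref{lumps}, $\frac14\Delta\log\tau_\infty=|b_\infty|^2+\pi\delta_0$. Thus $\partial^2\log\tau_\infty=\BB[|b_\infty|^2]-z^{-2}$ for $z\ne0$, and Lemma~\ref{darboux} gives
$$
(\partial^2+\db^2)b_\infty+4b_\infty\Re\BB\big[|b_\infty|^2\big]=4b_\infty\Re z^{-2}.
$$
If $b_\infty$ were a solitary wave profile, the right-hand side would equal $\omega b_\infty+iv\cdot\nabla b_\infty$. This is impossible, as the latter is $O(|z|^{-1})$ at the origin, while $|b_\infty\Re z^{-2}|$ is comparable to $|z|^{-2}$ along the ray $\arg z=\pi/8$.

Now for $c\in\HH$ consider the triple of degree five given by
\begin{gather*}
X=z+j,\qquad Y=z^3+3z^2j+(z-j)\,6it,\\
B=\tfrac15z^5-\overline z^3+\tfrac14(3z^4+\overline z^4)j+B_\infty\,6it+c.
\end{gather*}
It satisfies \eqref{free}, since $iY''=(z-j)6i$ and $XiY'-X'iY=B_\infty6i$. The image of a polynomial map from $\R^3$ to $\R^4$ has measure zero, so we can choose $c$ such that $B$ does not vanish for any $(z,t)$. Then $q=-[YB^{-1}X]_2$ is smooth. As $YB^{-1}X=5/z+O(|z|^{-2})$, locally uniformly in time, we have $q=O(|z|^{-2})$ and $\partial^2\log\tau=\BB[|q|^2]$. By Lemmas~\ref{darboux} and~\ref{lumps}, $q$ is a global solution of mass $5\pi$.

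Multiplying $Y$ and $B$ on the right by $(6it)^{-1}$, we see that $q(t,z)\to b_\infty(z)$ as $t\to\infty$ for every $z\ne0$, and hence weakly in $L^2$. On the other hand, along a subsequence all the terms on the right of \eqref{naive} tend weakly to zero, with the possible exception of one that converges to a solitary wave profile. As $b_\infty$ is neither zero nor such a profile, \eqref{naive} cannot hold.
\end{proof}

\end{document}
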